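\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\def\pf{\noindent{\textit{Proof.} }}
\def\qed{\hfill{q.e.d.}\smallskip\smallskip}
\def\R{\mathbb R}
\def\K{\mathcal K}
\def\Lie{\mathcal L}
\def\bg{\bar g}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dynamical uniqueness of the de Sitter spacetime]{Instability of static vacua without cosmological horizon and dynamical uniqueness of the de Sitter spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a spatially compact static vacuum with positive cosmological constant is linearly unstable unless exactly one of its horizons is cosmological. If that horizon has the greatest surface gravity, then the vacuum is either unstable or de Sitter. Hence no static vacuum in thermal equilibrium is stable, apart from the de Sitter spacetime. The dimension, the topology and the number of horizons are arbitrary, and no symmetry is assumed. We also show that each exponentially growing mode is the leading term of an exact vacuum solution which emerges from the static one in the infinite past.
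\end{abstract}

\maketitle

\section{Introduction}

We study the Einstein equation $\Ric_{\bg}=\Lambda\bg$ with $\Lambda>0$ in dimension $n+1\ge4$, and choose the unit of length so that $\Lambda=n$. A solution is {\em static} if it has the form
$$
\mathcal V=\R\times\Omega,\qquad \bg=-V^2dt^2+g,
$$
with $g$ and $V$ independent of $t$. The equation then reads
\begin{equation}\label{static}
\nabla^2V=V(\Ric-ng),\qquad \Delta V=-nV,
\end{equation}
where $\nabla^2$ denotes the Hessian, and $g$ has scalar curvature $n(n-1)$. We call $(\Omega,g,V)$ a {\em positive static triple} when $\overline\Omega$ is compact and connected, $g$ and $V$ are smooth on $\overline\Omega$, and $V$ is positive in $\Omega$ and zero on $\Sigma=\partial\Omega$. The components $\Sigma_1,\dots,\Sigma_k$ of $\Sigma$ are the {\em horizons}. They are totally geodesic. If $N$ is the inner unit normal, the {\em surface gravity} $\kappa_\alpha=N(V)$ is a positive constant on $\Sigma_\alpha$. When all the $\kappa_\alpha$ agree, the triple is in {\em thermal equilibrium}.

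Horizons are classified by the lowest eigenvalue of their Jacobi operator
$$
J=-\Delta_\Sigma-\Ric(N,N).
$$
We say that $\Sigma_\alpha$ is a {\em black hole}, {\em marginal} or {\em cosmological} horizon according as this eigenvalue is positive, zero or negative. The de Sitter triple, a unit hemisphere with a height function, has a single horizon, which is cosmological. The Schwarzschild--de Sitter triples have a black hole horizon and a cosmological one, and the first has the larger surface gravity. The Nariai triple has two marginal horizons.

Boucher, Gibbons and Horowitz \cite{BGH} proposed the following {\em cosmic no-hair conjecture}.

\begin{quote}
{\em A positive static triple with connected horizon is the de Sitter triple.}
\end{quote}

Their motivation was dynamical: if de Sitter space is to attract the solutions of the Einstein equation, it should have no static competitors. The conjecture holds under various conditions on the intrinsic geometry of the horizon. See \cite{BGH,C1,A} and the paper of Hijazi, Montiel and Raulot \cite{HMR}, which is our starting point and characterizes de Sitter by the Dirac spectrum of its horizon. Conditional uniqueness theorems for Schwarzschild--de Sitter are proved in \cite{BCM,T}.

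We now know that the competitors are numerous. Gibbons, Hartnoll and Pope \cite{GHP} disproved the conjecture for $4\le n\le8$. For $n=3$, static black binaries were found numerically in \cite{DGSW}, and solutions with several small black holes were constructed by LeFloch and Rozoy \cite{LR} and by McCormick \cite{Mc}. Moreover, Ozuch \cite{O} obtained triples in thermal equilibrium with arbitrarily many horizons, from Einstein metrics on connected sums of copies of $\mathbb S^2\times\mathbb S^2$ (see also \cite{LS,BL,CS}). What survives of the original problem is therefore to decide {\em which static vacua can be stable}. The Nariai solution and the examples of \cite{GHP} are unstable \cite{GP,GHP}, but the arguments use their symmetries. On the other hand, de Sitter and four-dimensional Schwarzschild--de Sitter have no growing perturbations \cite{KI,HV}.

To state our results, put $T=\partial_t$. A {\em perturbation} is a complex solution $\gamma$ of the linearized Einstein equation which is smooth across the future Killing horizons (see Section \ref{modes}). It is {\em pure gauge} if $\gamma=\Lie_\xi\bg$ on $\mathcal V$ for some vector field $\xi$. It is a {\em mode of frequency $s$} if $\Lie_T\gamma=s\gamma$. We call the triple {\em exponentially unstable} if
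\begin{itemize}
\item[(a)] it has a mode with $\re s>0$ which is not pure gauge.
\end{itemize}
We call it {\em unstable} if either (a) holds or there is linear growth, that is,
\begin{itemize}
\item[(b)] it has a perturbation such that $\Lie_T^2\gamma=0$ and $\Lie_T\gamma$ is not pure gauge.
\end{itemize}
Otherwise the triple is {\em stable}.

\begin{theorem}\label{main}
Let $(\Omega,g,V)$ be a positive static triple of dimension $n\ge3$, and let $\kappa_{\max}=\max_\alpha\kappa_\alpha$.
\begin{itemize}
\item[(i)] If all the horizons are black hole horizons, then the triple is unstable.
\item[(ii)] If some horizon $\Sigma_\alpha$ is marginal, then the triple is exponentially unstable, with $s=\kappa_\alpha$.
\item[(iii)] If some cosmological horizon has surface gravity $\kappa_{\max}$, then the triple is either exponentially unstable or the de Sitter triple.
\end{itemize}
\end{theorem}

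Part (i) is a vacuum counterpart of Eddington's instability of the Einstein static universe \cite{E}. Black holes take the place of the dust, and no homogeneity is needed. The three parts together give the no-hair theorem in its dynamical form.

\begin{theorem}\label{uniqueness}
A stable positive static triple has exactly one cosmological horizon, and its other horizons are black hole horizons. If it is in thermal equilibrium, then it is the de Sitter triple.
\end{theorem}

In particular, all the multi-horizon spacetimes of \cite{O} are unstable, and so is every counterexample to the conjecture above. For $n=3$, Ambrozio \cite{A} proved that an oriented triple with a cosmological horizon is simply connected. Thus every oriented three-dimensional triple with nontrivial fundamental group is unstable as well.

Exponential instability persists for the full Einstein equation. In the next statement $\mathcal W$ is the extension of $\mathcal V$ slightly beyond its future horizons, and $\tau$ is a time function on $\mathcal W$ with compact level sets and $T\tau=1$.

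\begin{theorem}\label{nonlinear}
Let $\gamma$ be a mode with $\sigma=\re s>0$ which is not pure gauge, taken real if $s$ is real. Then, on some region $\{\tau\le\tau_0\}$ of $\mathcal W$, there is a smooth Lorentzian metric $\bg'$ such that
$$
\Ric_{\bg'}=n\bg',\qquad \bg'=\bg+\re\gamma+O(e^{3\sigma\tau/2})\quad\hbox{as }\tau\to-\infty,
$$
with all derivatives. No Killing field of $\bg'$ converges to $T$ in $C^1$ as $\tau\to-\infty$.
\end{theorem}

The closest general results are those of Hollands and Wald \cite{HW} and Prabhu and Wald \cite{PW} on asymptotically flat black holes. There the kinetic part of the canonical energy is positive, and growth follows from a negative direction of the potential part. We adapt this scheme to prove (iii). It cannot prove (i), because in that case we shall see that the kinetic energy itself has exactly one negative direction. Such a system might merely oscillate. We use the Denjoy--Wolff theorem to produce a non-decaying mode, in the spirit of Pontryagin's theorem on indefinite inner products. We then exclude oscillations by showing that they would radiate through the horizons. The idea that negative energy and radiation together force growth goes back to Friedman \cite{F}.

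Three questions are not settled here. We do not know whether the growth in (i) is always exponential. We do not decide the stability of triples, such as those of \cite{LR,Mc}, in which some black hole has larger surface gravity than the cosmological horizon (see Remark \ref{rem}). Finally, without the stability hypothesis, we do not prove the conjecture for simply connected triples with $n=3$.

\section{Geometry of the kinetic energy}

For a symmetric $2$-tensor $K$ on $\overline\Omega$, write $\widetilde K=K-(\tr K)g$. Let $\K$ be the space of smooth real $K$ which satisfy the linearized momentum constraint $\dv\widetilde K=0$. The {\em kinetic energy} is the symmetric bilinear form
$$
Q(K,K')=\int_\Omega V\langle\widetilde K,K'\rangle,\qquad K,K'\in\K .
$$
Let $\K_0\subset\K$ be defined by $\widetilde K(N,\cdot)=0$ on $\Sigma$, and let $\K_c\subset\K_0$ consist of the tensors with compact support in $\Omega$.

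Clearly $g\in\K$. Further elements come from moving the time slice. For $u\in C^\infty(\overline\Omega)$, put
$$
Du=\nabla^2u-u(\Ric-ng).
$$
Then $\tr Du=\Delta u+nu$. The tensor $\widetilde{Du}=\nabla^2u-(\Delta u)g-u\Ric$ is divergence free, because the scalar curvature is constant. Since $\Sigma$ is totally geodesic, for $X$ tangent to $\Sigma$ we have
\begin{equation}\label{bdry}
\widetilde{Du}(N,N)=Ju,\qquad \widetilde{Du}(N,X)=X(Nu).
\end{equation}
By (\ref{static}), $VDu$ is the symmetrized covariant derivative of $V\nabla u-u\nabla V$. The divergence theorem therefore gives
\begin{equation}\label{green}
Q(K,Du)=\sum_\alpha\kappa_\alpha\int_{\Sigma_\alpha}u\,\widetilde K(N,N),\qquad K\in\K .
\end{equation}
For $K=Du$ this is a case of the Reilly formula of Li and Xia \cite{LX}. Note that $\K_0$ is $Q$-orthogonal to every $Du$.

\begin{lemma}\label{index}
If $K_*\in\K$ and $Q(K_*,K_*)<0$, then $Q$ is nonnegative on the $Q$-orthogonal complement of $K_*$ in $\K$.
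\end{lemma}

\pf
Let $K\in\K$ satisfy $\int_\Omega V\tr K=0$. The Dirichlet kernel of $\Delta+n$ is spanned by $V$, so we can solve $\Delta u+nu=\tr K$ with $u=0$ on $\Sigma$. By (\ref{green}), $Du$ is orthogonal to all of $\K$. As $K-Du$ is traceless,
$$
Q(K,K)=\int_\Omega V|K-Du|^2\ge0 .
$$
Thus $Q$ is nonnegative on a hyperplane of $\K$, and it cannot be negative definite on a plane.
\qed

\begin{lemma}\label{dense}
The space $\K_c$ is $L^2$-dense in $\K_0$.
\end{lemma}

\pf
We use the following theorem of Delay \cite{De}. Let $\Omega'\Subset\Omega$ be a smooth connected domain. Every smooth $1$-form which has compact support in $\Omega'$ and is $L^2$-orthogonal to the Killing fields of $\Omega'$ is the divergence of a smooth symmetric tensor supported in $\overline{\Omega'}$.

Let $K\in\K_0$, let $\rho$ be the distance to $\Sigma$, and let $\chi$ be a smooth function which is $0$ near $0$ and $1$ on $[1,\infty)$. Put $f=\dv(\chi(\rho/\varepsilon)\widetilde K)$. This form is supported in $\{0<\rho\le\varepsilon\}$. Since $\widetilde K(\nabla\rho,\cdot)=O(\rho)$, it is bounded uniformly in $\varepsilon$, along with its tangential derivatives.

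On a fixed collar we solve $\dv\varpi=f$ with
$\varpi=d\rho\otimes\eta+\eta\otimes d\rho+\psi\,d\rho^2$, where $\eta$ is tangential and $\varpi=0$ near $\Sigma$. This is the triangular system of ordinary differential equations
$$
\nabla_{\partial_\rho}\eta+(\Delta\rho)\eta+\nabla^2\rho(\eta,\cdot)=f^{\top},\qquad
\partial_\rho\psi+(\Delta\rho)\psi+\dv\eta=f(\partial_\rho).
$$
Hence $\varpi=O(\varepsilon)$, and the same holds for all its derivatives where $\rho\ge\varepsilon$. Fix a cutoff $\zeta$ supported in the collar and equal to $1$ near $\Sigma$. The tensors $\chi(\rho/\varepsilon)\widetilde K-\zeta\varpi$ have compact support in $\Omega$ and tend to $\widetilde K$ in $L^2$. Their divergences are supported in a fixed compact set, tend to $0$ in $C^\infty$, and are orthogonal to the Killing fields of $\Omega$.

Choose $\Omega'$ containing that compact set and so large that its Killing fields extend to $\Omega$. This is possible because the dimension of the Killing algebra stabilizes along an exhaustion. By Delay's theorem and the open mapping theorem, the divergences can be removed by corrections which are supported in $\overline{\Omega'}$ and tend to $0$.
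\qed

Our test perturbation is the uniform expansion $K=g$, corrected at the horizons. We shall see that its second time derivative is
$$
G=(n-1)V^2z+Pg,\quad\hbox{where}\quad z=\Ric-(n-1)g,\quad P=V^2+|\nabla V|^2 .
$$
We have $\widetilde G=(n-1)(V^2z-Pg)$, $\dv z=0$ and $dP=2Vz(\nabla V,\cdot)$, so $G\in\K$. On $\Sigma_\alpha$ we have $G=\kappa_\alpha^2g$.

\begin{proposition}\label{hubble}
{\rm(1)} If one horizon is cosmological, then the others are black hole horizons and $Q\ge0$ on $\K_0$.

{\rm(2)} If no horizon is marginal, there are functions $u,u'$ such that $H=g+Du$ and $H'=G+Du'$ belong to $\K_0$, and
\begin{align}
Q(H,H)&=-n(n-1)\int_\Omega V-\sum_\alpha\kappa_\alpha j_\alpha,\label{m0}\\
Q(H',H)&=-n(n-1)\int_\Omega VP-\sum_\alpha\kappa_\alpha^3j_\alpha .\label{m1}
\end{align}
Here $Ju=n-1$ on $\Sigma$, and $j_\alpha=\int_{\Sigma_\alpha}uJu$ is positive for each black hole horizon.
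\end{proposition}

\pf
Suppose that $\Sigma_1$ is cosmological. Let $u_*$ be a first eigenfunction of $J$ on $\Sigma_1$, extended so as to vanish on the other horizons. By (\ref{bdry}) and (\ref{green}), $Q(Du_*,Du_*)<0$. By Lemma \ref{index}, $Q\ge0$ on the complement of $Du_*$. This complement contains $\K_0$, and it contains $Dw$ whenever $w=0$ on $\Sigma_1$. So $J\ge0$ on the other horizons.

Now let $Jw=0$ on $\Sigma$. Then $Dw$ is a null vector in the complement of $Du_*$. By the Cauchy--Schwarz inequality it is orthogonal to this complement, and hence to all of $\K$. In particular
$$
0=Q(g,Dw)=-(n-1)\sum_\alpha\kappa_\alpha\int_{\Sigma_\alpha}w .
$$
Thus, on each horizon, the kernel of $J$ consists of functions with zero mean. It follows that no horizon is marginal, which proves (1). It also follows that $Ju=n-1$ is solvable on $\Sigma$. This solvability is obvious when all the horizons are black hole horizons.

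For (2), extend a solution $u$ to $\overline\Omega$ with $Nu=0$, and take $u'=\kappa_\alpha^2u$ near $\Sigma_\alpha$. Then $H,H'\in\K_0$ by (\ref{bdry}). Hence $Q(H,H)=Q(H,g)$ and $Q(H',H)=Q(H',g)$. The two formulas follow from (\ref{green}), since $j_\alpha=(n-1)\int_{\Sigma_\alpha}u$.
\qed

\section{Modes and radiation through the horizons}\label{modes}

A static triple is real analytic. Near $\Sigma_\alpha$, with $\kappa=\kappa_\alpha$, we have $g=d\rho^2+\mu(\rho^2,x)$ and $V=\kappa\rho\,w(\rho^2,x)$, where $\mu$ and $w$ are analytic and $w(0,x)=1$ (see \cite{C2}). In the Kruskal coordinates $U=\rho e^{\kappa t}$ and $W=-\rho e^{-\kappa t}$,
$$
\bg=-dU\,dW+\mu-\frac{w^2-1}{4\rho^2}(W\,dU-U\,dW)^2,\qquad T=\kappa(U\partial_U-W\partial_W).
$$
As $\rho^2=-UW$, the metric extends analytically to small $|UW|$. The surface $\Sigma_\alpha$ is $\{U=W=0\}$, and the future horizon is $\mathcal H_\alpha=\{W=0,\ U>0\}$.

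Let $\mathcal W$ be the union of $\mathcal V$ and the regions $\{U>0,\ 0\le UW\le\delta\}$. We decrease $\delta>0$ whenever convenient. The boundary of $\mathcal W$ is spacelike, and future directed causal curves can only exit through it. There is an analytic function $\tau$ on $\mathcal W$ with $T\tau=1$ whose level sets are compact and spacelike. To obtain it, take $\kappa^{-1}\log U+CUW$ with $C$ large near $\mathcal H_\alpha$, glue it to $t$, and approximate analytically. We arrange that $\{\tau=0\}$ lies in the future of $\{t=0\}$.

In the de Donder gauge $\dv(\gamma-\frac12(\tr\gamma)\bg)=0$, the linearized Einstein equation becomes $\square\gamma=0$. Here $\square$ is a $T$-invariant wave operator with scalar principal symbol and analytic coefficients. By the energy estimate, its solutions grow at most exponentially in $\tau$. We shall use three known facts.

\begin{itemize}
\item[(F1)] The operator $e^{-s\tau}\square\,e^{s\tau}$, acting on smooth $T$-invariant tensors on $\mathcal W$, is invertible for large $\re s$, and its inverse extends meromorphically to $\mathbb C$. This is due to Vasy \cite{V}; see also \cite{Wa,HV}. It requires no hypothesis on trapped geodesics.
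\item[(F2)] If $\gamma$ is smooth, $\square\gamma=0$ and $(\Lie_T-s)^d\gamma=0$ for some $d$, then $\gamma$ is analytic on a neighbourhood of $\mathcal V\cup\bigcup_\alpha\mathcal H_\alpha$. In $\mathcal V$ this is elliptic regularity. At the horizons it is the theorem of Petersen and Vasy \cite{PV}, based on \cite{GZ}, applied to the triangular system satisfied by the coefficients of the powers of $\tau$.
\item[(F3)] If $\gamma$ is analytic, each local solution of $\Lie_\xi\bg=\gamma$ is analytic and continues along every path. As in Nomizu's theorem \cite{N}, the reason is that $(\xi,\nabla\xi,1)$ is parallel for an analytic connection. In particular, a solution on $\mathcal V$ extends to $\mathcal W$.
\end{itemize}

By an {\em observable} we mean a functional $a$, given by integrating a linear differential expression in $\gamma$ over a compact submanifold of $\mathcal V\cup\bigcup_\alpha\mathcal H_\alpha$, such that $a(\Lie_\xi\bg)=0$ for every vector field $\xi$ on $\mathcal W$. Let $\phi_t$ be the flow of $T$.

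\begin{lemma}\label{poles}
Let $\gamma$ be a smooth solution of the linearized Einstein equation in de Donder gauge on $\{\tau\ge0\}$, and let $a$ be an observable. Then
$$
\hat a(s)=\int_{t_0}^\infty e^{-st}a(\phi_t^*\gamma)\,dt
$$
extends meromorphically to $\mathbb C$, with principal parts independent of $t_0$. Each pole is the frequency of an analytic mode which is not pure gauge. If $0$ is a pole of order at least two, then {\rm(b)} holds.
\end{lemma}

\pf
By (F1), the Laplace transform $\hat\gamma(s)$ of $\gamma$ with respect to $\tau$ is meromorphic. The function $\hat a(s)$ differs from $a(e^{s\tau}\hat\gamma(s))$ by an entire function.

Let $s_0$ be a pole of $\hat a$, and let $\Gamma$ be the residue of $e^{s\tau}\hat\gamma(s)$ at $s_0$. Both $\square$ and the gauge operator send $e^{s\tau}\hat\gamma(s)$ to entire functions of $s$. So $\Gamma$ is a perturbation in de Donder gauge. The tensors $\Gamma_i=(\Lie_T-s_0)^i\Gamma$ vanish for large $i$, and they are analytic by (F2). Moreover,
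\begin{equation}\label{res}
a(\phi_t^*\Gamma)=\mathop{\rm Res}_{s=s_0}e^{st}\hat a(s)\not\equiv0,
\end{equation}
so $\Gamma$ is not pure gauge, by (F3).

Let $i$ be the largest index for which $\Gamma_i$ is not pure gauge. Then $\Gamma_{i+1}=\Lie_\xi\bg$ with $\xi$ analytic on $\mathcal W$. Integrating along $T$ from $\{\tau=0\}$, we find an analytic $\Xi$ with $(\Lie_T-s_0)\Xi=\xi$. The required mode is $\Gamma_i-\Lie_\Xi\bg$.

If $s_0=0$ is a multiple pole, then (\ref{res}) is not constant, and so $i\ge1$. We then solve $\Lie_T^2\Xi=\xi$ instead, and $\Gamma_{i-1}-\Lie_\Xi\bg$ satisfies (b).
\qed

The next result says that a static vacuum cannot oscillate. The induction in its proof is modelled on that of Moncrief and Isenberg \cite{MI}.

\begin{proposition}\label{rellich}
Every analytic mode $\gamma$ of frequency $s\in i\R\setminus\{0\}$ is pure gauge.
\end{proposition}

\pf
Near a future horizon $\mathcal H=\mathcal H_\alpha$ we take analytic Gaussian null coordinates. In these, $T=\partial_v$, $\mathcal H=\{r=0\}$ and
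$$
\bg=2\,dv\,dr-2A\,dv^2-2B_i\,dx^idv+\mu_{ij}\,dx^idx^j,
$$
with $A=\kappa r+O(r^2)$ and $B=O(r)$. On $\mathcal H$ we have $\nabla_TT=\kappa T$, and $\nabla_{\partial_i}T$ is a multiple of $T$.

{\em Step 1: choice of gauge.} We construct near $\mathcal H$ an analytic $\xi$ with $\Lie_T\xi=s\xi$ such that
\begin{equation}\label{gauge}
\gamma'=\gamma+\Lie_\xi\bg=-2p\,dv^2-2q_i\,dx^idv+m_{ij}\,dx^idx^j,
\end{equation}
where $p=O(r^2)$ and $q=O(r)$. On $\mathcal H$ we have $(\Lie_\xi\bg)_{vv}=2(s-\kappa)\xi_v$, and $(\Lie_\xi\bg)_{vi}$ equals $s\xi_i$ plus terms in $\xi_v$. So we can choose $\xi_v$ and $\xi_i$ on $\mathcal H$ to make $\gamma'_{vv}=\gamma'_{vi}=0$ there. The condition $\gamma'(\partial_r,\cdot)=0$ is a triangular system of ordinary differential equations in $r$. It determines $\xi$ once $f=\xi_r|_{\mathcal H}$ is chosen. The contribution of $f$ to the component $\xi_v$ is $-(s+2\kappa)fr+O(r^2)$, and its contribution to $\gamma'_{vv}$ is $-2s(s+\kappa)fr+O(r^2)$. Hence we can choose $f$ so that $p=O(r^2)$. We do this at every horizon, and cut off $\xi$ to obtain a global smooth mode $\gamma'$.

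{\em Step 2: $m=0$ on the horizons.} The linearized Raychaudhuri equation on $\mathcal H$ reads $s(s-\kappa)\tr_\mu m=0$. Thus both $\tr\gamma'$ and $\gamma'(T,\cdot)$ vanish on $\mathcal H$. For any two perturbations, the symplectic current
\begin{align*}
Y^c={}&\gamma_2^{ab}\nabla_a\gamma_{1b}{}^c-\tfrac12\gamma_2^{ab}\nabla^c\gamma_{1ab}-\tfrac12\gamma_2^{cb}\nabla_b\tr\gamma_1\\
&-\tfrac12(\tr\gamma_2)\big(\nabla_b\gamma_1^{bc}-\nabla^c\tr\gamma_1\big)-(1\leftrightarrow2)
\end{align*}
is divergence free (cf.\ \cite{HW}). Take $\gamma_1=\gamma'$, and let $\gamma_2$ be its complex conjugate. Since $s$ is imaginary, $Y$ is $T$-invariant, and on each horizon
$$
\bg(Y,T)=-\tfrac12(s-\bar s)|m|^2=-s|m|^2 .
$$
Integrate $\dv Y$ over the part of $\{0\le\tau\le1\}$ bounded by the horizons. The contributions of the two slices cancel, and those of the horizons are multiples of $s$ of one sign. So $m=0$ on every horizon.

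{\em Step 3: $\gamma'=0$ near the horizons.} We use the Ricci tensor in Gaussian null coordinates, which is written out in \cite{MI,HIW}. On $\mathcal H$, the component $R_{vi}$ is a nonzero multiple of $\partial_v\partial_rB_i$ plus terms containing $\partial_i\partial_rA$ or $\partial_v\mu$. Its linearization gives $s\,\partial_rq=0$ on $\mathcal H$. Thus
$$
m=O(r^l),\qquad p=O(r^{l+1}),\qquad q=O(r^{l+1})
$$
holds for $l=1$. Assume it for some $l\ge1$. Modulo $O(r^l)$, the $ij$ component of the linearized equation is
$$
-s\,\partial_rm-\kappa\,\partial_r(r\partial_rm)\equiv0 .
$$
As $l(s+l\kappa)\ne0$, we get $m=O(r^{l+1})$. Modulo $O(r^l)$, the $ri$ and $rv$ components then reduce to $\partial_r^2q\equiv0$ and $\partial_r^2p\equiv0$. This completes the induction. By analyticity, $\gamma'=0$ near $\mathcal H$.

{\em Step 4: continuation.} By (F3), the local solution $-\xi$ of the equation $\Lie_X\bg=\gamma$ continues along every path, and it keeps the frequency $s$. Two determinations differ by a local Killing field $Z$ with $[T,Z]=sZ$. Continue $Z$ to a point of $\Sigma_\alpha$ in the Kruskal chart. There $T$ vanishes, and its linear part has the eigenvalues $0$ and $\pm\kappa$. So $\Lie_T$ acts on $1$-jets of vector fields with real eigenvalues. Hence the $1$-jet of $Z$ vanishes, and $Z=0$. Therefore the continuation is single valued, and $\gamma$ is pure gauge.
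\qed

\section{Proofs of Theorems \ref{main}, \ref{uniqueness} and \ref{nonlinear}}

For a real solution $\gamma$ of the linearized equation on $\mathcal V$, let $h_t$ and $K_t$ be the variations of the metric and of the second fundamental form of the slice $\{t\}\times\Omega$. If $\nu$ and $\beta$ are the variations of lapse and shift, then $\dv\widetilde K_t=0$ and
\begin{equation}\label{adm}
\partial_th=2VK+\Lie_\beta g,\qquad \partial_tK=F(h)+D\nu ,
\end{equation}
where $F$ is the derivative of $g\mapsto\nabla^2V-V(\Ric-ng)$. If one of two solutions has spatially compact support, their symplectic product
$$
\omega(\gamma,\gamma')=\int_\Omega\big(\langle\widetilde K_t,h'_t\rangle-\langle\widetilde K'_t,h_t\rangle\big)
$$
is independent of $t$ and gauge invariant.

Given $K\in\K_c$, let $\gamma$ be the solution in de Donder gauge which vanishes at $t=0$ and has $K_0=K$. By time reflection, $K_t$ is even and $h_t$ is odd in $t$. Light rays need an infinite time $t$ to reach $\Sigma$, so $K_t\in\K_c$. Extending the data by zero across $\Sigma$ in the Kruskal charts, we see that $\gamma$ is smooth on $\{\tau\ge0\}$.

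The functional $a(\gamma)=\frac12\int_\Omega\langle\widetilde K,h_0\rangle$ is an observable, because the slice is totally geodesic and $\dv\widetilde K=0$. Write $a(t)=a(\phi_t^*\gamma)$. By (\ref{adm}),
$$
c(t):=a'(t)=Q(K,K_t).
$$
Put $b(t,t')=\int_\Omega\langle\widetilde K_t,h_{t'}\rangle$. Conservation of $\omega(\gamma,\phi_{t'-t}^*\gamma)$ gives $b(t,t')-b(t',t)=2a(t'-t)$. Replacing $t$ by $-t$ and adding, we get $b(t,t')=a(t'+t)+a(t'-t)$. Differentiation in $t'$ yields
\begin{equation}\label{cos}
Q(K_t,K_{t'})=\tfrac12\big(c(t+t')+c(t-t')\big).
\end{equation}
Define $M(s^2)=\hat a(s)=\int_0^\infty e^{-st}a(t)\,dt$ for large real $s$, and write $\lambda=s^2$ and $\lambda'=s'^2$. The Laplace transform of $c$ is $sM(\lambda)$. That of (\ref{cos}) in both variables is
\begin{equation}\label{kernel}
ss'\,\frac{M(\lambda')-M(\lambda)}{\lambda-\lambda'} .
\end{equation}
Since $a$ is odd, $M(\lambda)=c(0)/\lambda+O(\lambda^{-2})$ as $\lambda\to+\infty$.

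Recall that a {\em Pick function} is a holomorphic function on the upper half-plane with nonnegative imaginary part. L\"owner's theorem \cite{Do} states that a real $C^1$ function $\varphi$ on an interval continues analytically to a Pick function if the kernel $(\varphi(\lambda)-\varphi(\lambda'))/(\lambda-\lambda')$ is positive semidefinite.

\medskip
\noindent{\em Proof of Theorem \ref{main}} (i).
All the $j_\alpha$ are positive, so $Q(H,H)<0$ by (\ref{m0}). By Lemma \ref{dense} there is $K\in\K_c$ with $Q(K,K)=-1$. The tensors $K_t+c(t)K$ are orthogonal to $K$. By Lemma \ref{index}, their Gram kernel
$$
Q(K_t,K_{t'})+c(t)c(t')
$$
is positive semidefinite. Take its Laplace transform, use (\ref{kernel}) and divide by $ss'M(\lambda)M(\lambda')$. We find that
$$
\varphi(\lambda)=\lambda+\frac1{M(\lambda)}
$$
satisfies L\"owner's condition on a half-line. So $\varphi$ is a Pick function, and it is bounded as $\lambda\to+\infty$. By Lemma \ref{poles} and analytic continuation,
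\begin{equation}\label{fixed}
\varphi(s^2)-s^2=\frac1{\hat a(s)}\qquad\hbox{for }\re s>0,\ \im s>0 .
\end{equation}
If $\varphi$ has a fixed point in the upper half-plane, then $\hat a$ has a pole with $\re s>0$, and (a) holds by Lemma \ref{poles}.

Suppose that there is no such fixed point. We claim that some $\lambda_0\in\R$ satisfies
\begin{equation}\label{wolff}
|\varphi(\lambda_0+iy)-\lambda_0|\le y\qquad\hbox{for all }y>0 .
\end{equation}
This is clear if $\varphi$ is a real constant. Otherwise $\varphi$ maps the half-plane into itself. The Denjoy--Wolff theorem \cite{Sh} then provides $\lambda_0\in\R\cup\{\infty\}$ such that $\varphi$ maps each closed horodisc at $\lambda_0$ into itself. If $\lambda_0=\infty$, then $\varphi(\lambda)-\lambda$ is a Pick function. It is then nondecreasing on the half-line, which contradicts the boundedness of $\varphi$. So $\lambda_0$ is finite, and the horodisc of diameter $y$ gives (\ref{wolff}).

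Let $s_0$ be the square root of $\lambda_0$ in the closed first quadrant. By (\ref{fixed}) and (\ref{wolff}),
$$
|\hat a(s)|\ge\frac1{2|s^2-s_0^2|}
$$
along a curve which ends at $s_0$. Thus $s_0$ is a pole of $\hat a$, and its order is at least two if $s_0=0$. Lemma \ref{poles} and Proposition \ref{rellich} exclude $\lambda_0<0$. By Lemma \ref{poles}, we obtain (a) if $\lambda_0>0$, and (b) if $\lambda_0=0$.
\qed

\medskip
\noindent{\em Proof of Theorem \ref{main}} (ii).
Let $u_0>0$ satisfy $Ju_0=0$ on $\Sigma_\alpha$. On $\{W=0\}$, the field $L=\partial_U$ is an affinely parametrized null generator. For $U\ge0$ let $S_U$ be the corresponding cross-section, identified with $\Sigma_\alpha$ along the generators. Let $\theta_U(\gamma)$ be the first variation of its expansion in the direction $L$.

All cross-sections of the horizon have zero expansion for $\bg$. Hence $\theta_U(\Lie_\xi\bg)$ depends only on $f=\bg(\xi,L)|_{S_U}$, and we write it as $J_Uf$. The flow of $T$ multiplies $\theta$ and $f$ by the same factor, so $J_U$ is independent of $U>0$. By continuity it equals $J_0$. Taking $\xi$ tangent to $\{t=0\}$ shows that $J_0=J$. Therefore
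$$
I(U)=\int_{\Sigma_\alpha}u_0\,\theta_U(\gamma)
$$
is gauge invariant. By solving $2\partial_Uf=-\gamma(L,L)$, we can pass to a gauge in which $\{W=0\}$ remains null to first order. The linearized Raychaudhuri equation then gives $\partial_U\theta_U=0$. So $I$ is constant.

Now take a de Donder solution with Cauchy data $(h_0,K_0)=(0,g)$. These data satisfy the linearized constraints on both sides of $\Sigma$, so the solution is smooth on $\{\tau\ge0\}$. Its $\theta_0$ is a positive multiple of $\tr_\Sigma g=n-1$, so $I\ne0$. The observable $\gamma\mapsto\int_{\Sigma_\alpha}u_0\theta_1(\gamma)$ takes the value $e^{\kappa_\alpha t}I$ on $\phi_t^*\gamma$. Its Laplace transform has a pole at $\kappa_\alpha$, and Lemma \ref{poles} applies.
\qed

\medskip
\noindent{\em Proof of Theorem \ref{main}} (iii).
By Proposition \ref{hubble}, no horizon is marginal and $Q\ge0$ on $\K_0$. Assume that (a) fails. We first show that
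\begin{equation}\label{necessary}
Q(H',H)\le0 .
\end{equation}

Let $K\in\K_c$. The kernel (\ref{kernel}) is now positive semidefinite, so $-M$ is a Pick function. In view of its decay, $M(\lambda)=\int(\lambda-x)^{-1}d\varrho(x)$ for a positive measure $\varrho$ of mass $c(0)$. By Lemma \ref{poles}, $M$ is analytic and real along $(0,\infty)$, so $\varrho$ is supported in $(-\infty,0]$. Thus $c(t)=\int\cos(t\sqrt{|x|})\,d\varrho(x)\le c(0)$, and (\ref{cos}) gives $Q(K_t,K_t)\le Q(K,K)$. The maps $K\mapsto K_t$ therefore extend to a strongly continuous family of contractions $C_t$ on the Hilbert space obtained by completing $(\K_c,Q)$ modulo null vectors. By Lemma \ref{dense}, this space contains $H$ and $H'$.

The data $(2Vg,0)$ satisfy the linearized constraints, since $\Delta V=-nV$. Let $\gamma^\sharp$ be a solution with these data. The formulas for a conformal change of metric give
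$$
F(2Vg)=-2\,dV\otimes dV+(n-2)V\nabla^2V+(|\nabla V|^2+nV^2)g=G-D(V^2).
$$
By (\ref{adm}), the data of $\Lie_T\gamma^\sharp$ and $\Lie_T^2\gamma^\sharp$ are gauge equivalent to $(0,G)$ and $(2VG,0)$. If $\gamma$ is the solution associated with $K\in\K_c$, it follows that
$$
\frac{d^2}{dt^2}Q(K_t,g)=\frac12\,\frac{d^2}{dt^2}\,\omega(\phi_t^*\gamma,\gamma^\sharp)
=\frac12\,\omega(\phi_t^*\gamma,\Lie_T^2\gamma^\sharp)=Q(K_t,G).
$$
By (\ref{green}), we may replace $g$ and $G$ here by $H$ and $H'$. We integrate twice, using that $K_t$ is even, and let $K\to H$. This gives
$$
Q(C_tH,H)=Q(H,H)+\int_0^t(t-t')\,Q(C_{t'}H,H')\,dt' .
$$
The left side is at most $Q(H,H)$. Letting $t\to0$, we obtain (\ref{necessary}).

On the other hand, (\ref{m0}) and (\ref{m1}) give
\begin{multline*}
Q(H',H)=\kappa_{\max}^2Q(H,H)+n(n-1)\int_\Omega V(\kappa_{\max}^2-P)\\
+\sum_\alpha\kappa_\alpha(\kappa_{\max}^2-\kappa_\alpha^2)j_\alpha .
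\end{multline*}
The first term is nonnegative. So is the sum, since the cosmological horizon does not contribute to it. For the middle term we use Lindblom's identity
$$
\tfrac12\Delta P-\frac{\langle\nabla P,\nabla V\rangle}{2V}=|\nabla^2V+Vg|^2,
$$
as in \cite{C1,HMR}. By the maximum principle, it implies $P\le\kappa_{\max}^2$. Hence (\ref{necessary}) forces $P$ to be constant, and then $\nabla^2V=-Vg$. By Reilly's version of the Obata theorem \cite{Re}, $(\overline\Omega,g)$ is a unit hemisphere and $V$ is a height function.
\qed

\begin{remark}\label{rem}{\rm
The proof of (\ref{necessary}) made no use of the hypothesis on surface gravities. So any triple with a cosmological horizon is exponentially unstable as soon as
$$
n(n-1)\int_\Omega VP+\sum_\alpha\kappa_\alpha^3j_\alpha<0 .
$$
We do not know whether this inequality holds whenever there are at least two black holes.
}\end{remark}

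\noindent{\em Proof of Theorem \ref{uniqueness}.}
By (i) and (ii), a stable triple has a cosmological horizon. By Proposition \ref{hubble}, its other horizons are black hole horizons. In thermal equilibrium, (iii) applies.
\qed

\medskip
\noindent{\em Proof of Theorem \ref{nonlinear}.}
We construct an approximate solution of high order and then correct it, as in Grenier's method \cite{Gr}. Write $E(\bg')=\Ric_{\bg'}-n\bg'$, and let $E'$ be its derivative at $\bg$. Let $\mathcal E_l$ be the space of real finite sums of terms $e^{z\tau}\tau^iS$, where $\re z=l\sigma$ and $S$ is a smooth $T$-invariant tensor on $\mathcal W$.

We seek a formal solution $\bg+\sum_{l\ge1}\gamma_l$ with $\gamma_l\in\mathcal E_l$ and $\gamma_1=\re\gamma$. At step $l$ we must solve $E'\gamma_l=S_l$, where $S_l\in\mathcal E_l$ is determined by the previous terms. The contracted Bianchi identity gives $\dv(S_l-\frac12(\tr S_l)\bg)=0$.

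The associated inhomogeneous linearized constraints can be solved on $\{\tau=0\}$. Indeed, extend their right-hand side, with compact support, to a slightly larger slice. The kernel of the adjoint operator consists of Killing initial data. It is finite dimensional, and its nonzero elements cannot vanish on an open set. So we can modify the extension outside $\mathcal W$ to make it orthogonal to this kernel, and then solve the constraints by \cite{CD}.

Evolving in de Donder gauge, we obtain $\psi$ with $E'\psi=S_l$ on $\{\tau\ge0\}$. The Laplace transform $\hat S_l$ is rational in $s$, so $\hat\psi$ is meromorphic by (F1). Let $\gamma_l$ be the sum of the residues of $e^{s\tau}\hat\psi(s)$ at the poles of $\hat S_l$. Then $\gamma_l\in\mathcal E_l$ and $E'\gamma_l=S_l$.

Borel summation gives a smooth metric $\bg_\infty\sim\bg+\sum\gamma_l$. As $\tau\to-\infty$, the error $E(\bg_\infty)$ and its derivatives decay faster than every exponential. We put $\bg'=\bg_\infty+w$ and impose the wave map gauge relative to $\bg_\infty$. The reduced Einstein equation is a quasilinear wave equation for $w$ with source $E(\bg_\infty)$.

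For $\tau$ very negative and $w$ small, the slices and the boundary of $\mathcal W$ remain spacelike, so no boundary condition is needed. Consider the solution with zero data at $\tau=-j$. As long as it is small in a fixed high Sobolev norm, the energy estimates give, for every order $d$,
$$
\|w(\tau)\|_{H^{d+1}}+\|\partial_\tau w(\tau)\|_{H^d}\le C_d\int_{-\infty}^\tau e^{C_d(\tau-\tau')}\|E(\bg_\infty)(\tau')\|_{H^d}\,d\tau' .
$$
The right side is independent of $j$ and decays faster than every exponential. By continuity, these solutions exist up to a common time $\tau_0$. A subsequence converges to a smooth solution with the same bounds. Its gauge vector satisfies a homogeneous linear wave equation and decays faster than every exponential, so it vanishes by the energy estimate. Thus $E(\bg')=0$, and $\bg'$ has the stated expansion.

Finally, suppose that $T+\zeta$ is a Killing field of $\bg'$ and that $\zeta\to0$ in $C^1$. Then
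$$
\Lie_\zeta\bg=-\re(s\gamma)+o(e^{\sigma\tau}).
$$
Translate this identity by times $t_j\to-\infty$ for which $e^{it_j\im s}$ is constant, and multiply it by $e^{-\sigma t_j}$. By Korn's inequality, the Killing operator has closed range in $L^2$ on each smooth compact domain. Hence $\re(s\gamma)$ is pure gauge on each such domain of $\mathcal V$. It is then pure gauge on $\mathcal V$, because the Killing fields of large domains extend. If $s$ is not real, another choice of phase gives the same conclusion for $\im(s\gamma)$. So $\gamma$ is pure gauge, a contradiction.
\qed

\begin{thebibliography}{DGSW}

\bibitem[A]{A} L. Ambrozio, {\em On static three-manifolds with positive scalar curvature}, J. Differential Geom. 107 (2017).

\bibitem[BCM]{BCM} S. Borghini, P. T. Chru\'sciel, L. Mazzieri, {\em On the uniqueness of Schwarzschild--de Sitter spacetime}, Arch. Ration. Mech. Anal. 247 (2023).

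\bibitem[BGH]{BGH} W. Boucher, G. W. Gibbons, G. T. Horowitz, {\em Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984).

\bibitem[BL]{BL} K. Broder, R. A. Lafuente, {\em $T^2$-invariant Einstein metrics on closed 4-manifolds}, arXiv:2610.18219.

\bibitem[C1]{C1} P. T. Chru\'sciel, {\em Remarks on rigidity of the de Sitter metric}, unpublished note.

\bibitem[C2]{C2} P. T. Chru\'sciel, {\em On analyticity of static vacuum metrics at non-degenerate horizons}, Acta Phys. Polon. B 36 (2005).

\bibitem[CD]{CD} P. T. Chru\'sciel, E. Delay, {\em On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}, M\'em. Soc. Math. Fr. 94 (2003).

\bibitem[CS]{CS} A. C.-P. Chu, D. Stern, {\em A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem[De]{De} E. Delay, {\em Smooth compactly supported solutions of some underdetermined elliptic PDE, with gluing applications}, Comm. Partial Differential Equations 37 (2012).

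\bibitem[DGSW]{DGSW} \'O. J. C. Dias, G. W. Gibbons, J. E. Santos, B. Way, {\em Static black binaries in de Sitter space}, Phys. Rev. Lett. 131 (2023).

\bibitem[Do]{Do} W. F. Donoghue, {\em Monotone matrix functions and analytic continuation}, Springer, 1974.

\bibitem[E]{E} A. S. Eddington, {\em On the instability of Einstein's spherical world}, Mon. Not. R. Astron. Soc. 90 (1930).

\bibitem[F]{F} J. L. Friedman, {\em Ergosphere instability}, Comm. Math. Phys. 63 (1978).

\bibitem[GZ]{GZ} J. Galkowski, M. Zworski, {\em Analytic hypoellipticity of Keldysh operators}, Proc. Lond. Math. Soc. 123 (2021).

\bibitem[GHP]{GHP} G. W. Gibbons, S. A. Hartnoll, C. N. Pope, {\em Bohm and Einstein--Sasaki metrics, black holes, and cosmological event horizons}, Phys. Rev. D 67 (2003).

\bibitem[GP]{GP} P. Ginsparg, M. J. Perry, {\em Semiclassical perdurance of de Sitter space}, Nuclear Phys. B 222 (1983).

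\bibitem[Gr]{Gr} E. Grenier, {\em On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem[HMR]{HMR} O. Hijazi, S. Montiel, S. Raulot, {\em Uniqueness of the de Sitter spacetime among static vacua with positive cosmological constant}, Ann. Global Anal. Geom. 47 (2015).

\bibitem[HV]{HV} P. Hintz, A. Vasy, {\em The global non-linear stability of the Kerr--de Sitter family of black holes}, Acta Math. 220 (2018).

\bibitem[HIW]{HIW} S. Hollands, A. Ishibashi, R. M. Wald, {\em A higher dimensional stationary rotating black hole must be axisymmetric}, Comm. Math. Phys. 271 (2007).

\bibitem[HW]{HW} S. Hollands, R. M. Wald, {\em Stability of black holes and black branes}, Comm. Math. Phys. 321 (2013).

\bibitem[KI]{KI} H. Kodama, A. Ishibashi, {\em A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Progr. Theoret. Phys. 110 (2003).

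\bibitem[LR]{LR} P. G. LeFloch, L. Rozoy, {\em Schwarzschild--de Sitter space is not rigid}, arXiv:2611.31019.

\bibitem[LX]{LX} J. Li, C. Xia, {\em An integral formula and its applications on sub-static manifolds}, J. Differential Geom. 113 (2019).

\bibitem[LS]{LS} M. Li, S. Sun, {\em Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem[Mc]{Mc} McCormick, {\em Static systems with many black holes and positive cosmological constant}, arXiv:2612.13691.

\bibitem[MI]{MI} V. Moncrief, J. Isenberg, {\em Symmetries of cosmological Cauchy horizons}, Comm. Math. Phys. 89 (1983).

\bibitem[N]{N} K. Nomizu, {\em On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960).

\bibitem[O]{O} T. Ozuch, {\em Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[PV]{PV} O. Petersen, A. Vasy, {\em Analyticity of quasinormal modes in the Kerr and Kerr--de Sitter spacetimes}, Comm. Math. Phys. 402 (2023).

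\bibitem[PW]{PW} K. Prabhu, R. M. Wald, {\em Black hole instabilities and exponential growth}, Comm. Math. Phys. 340 (2015).

\bibitem[Re]{Re} R. C. Reilly, {\em Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).

\bibitem[Sh]{Sh} J. H. Shapiro, {\em Composition operators and classical function theory}, Springer, 1993.

\bibitem[T]{T} B. Tian, {\em Uniqueness of axisymmetric static triples on $\mathbb S^2\times I$}, arXiv:2612.29932.

\bibitem[V]{V} A. Vasy, {\em Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).

\bibitem[Wa]{Wa} C. M. Warnick, {\em On quasinormal modes of asymptotically anti-de Sitter black holes}, Comm. Math. Phys. 333 (2015).

\end{thebibliography}

\end{document}
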